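\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}\newcommand\C{\mathbb C}
\newcommand\GG{\mathbb G}\newcommand\HH{\mathbb H}
\newcommand\NN{\mathbb N}\newcommand\PP{\mathbb P}\newcommand\TT{\mathbb T}
\newcommand\A{\mathbb A}\newcommand\Af{\mathbb A_{\mathrm f}}
\newcommand\Kf{K_{\mathrm f}}\newcommand\GQ{G_{\Q}}
\newcommand\lieg{\mathfrak g}\newcommand\bs{\backslash}
\newcommand\cA{\mathcal A}\newcommand\cD{\mathcal D}\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}\newcommand\cS{\mathcal S}\newcommand\cV{\mathcal V}
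\newcommand\Ex{\mathbf E}\newcommand\eps{\epsilon}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\ip[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\newcommand\SL{\mathrm{SL}}\newcommand\SO{\mathrm{SO}}

\begin{document}

\title{Absolute continuity of arithmetic quantum limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact congruence quotient of any adjoint $\Q$-simple group,
every weak-$*$ limit of the $L^2$-masses of Hecke eigenfunctions is absolutely
continuous. No invariance under a flow is assumed, so this excludes scarring on
any null set in the weight and level aspects. In the eigenvalue aspect it implies
arithmetic quantum unique ergodicity. On noncompact quotients we obtain absolute
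continuity if the forms are tempered at one split prime, or if the limit is
invariant under a maximal split torus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $X$ be a congruence quotient of a semisimple Lie group, with Haar probability
measure $dx$, and let $\phi_j\in L^2(X)$ be Hecke eigenfunctions of norm one. The
weak-$*$ limits of the measures $|\phi_j|^2dx$ are called \emph{arithmetic quantum
limits}. For Maass forms of growing eigenvalue, the arithmetic quantum unique
ergodicity (AQUE) conjecture \cite{RS,SV1} predicts that these limits are uniform.
Similar behaviour is expected of forms of growing weight or level. The most drastic
way for this to fail is \emph{scarring}, the concentration of a positive proportion
of the mass on a set of measure zero.

In the eigenvalue aspect the limit lifts to a measure invariant under a
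diagonalizable flow, and one can appeal to measure rigidity. In this way
Lindenstrauss \cite{Lin} proved AQUE for compact surfaces, using an entropy bound
obtained with Bourgain \cite{BL}; Soundararajan \cite{Sound} completed the case of
the modular surface. Silberman and Venkatesh \cite{SV1,SV2} treated non-degenerate
limits for division algebras of prime degree, and Shem-Tov and Silberman \cite{SS3}
treated hyperbolic $3$-manifolds. Rigidity theorems such as \cite{EL} leave closed
orbits of subgroups to be excluded, and the general amplifiers of Marshall
\cite{Mar} do this only for subgroups that are sufficiently small. On hyperbolic
$4$-manifolds, Shem-Tov and Silberman \cite{SS4} showed that the only possible scars
are totally geodesic hypersurfaces, whose stabilizers are too large for that method.
De Faveri and Shem-Tov then ruled out escape of mass \cite{dFS1}, and excluded the
hypersurfaces for the special family of Pitale lifts \cite{dFS2}. The latter paper
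mentions work in progress with Marshall on general forms in dimension $4$.

In the weight aspect there is no such flow, and much less is known. Holowinsky and
Soundararajan \cite{HS} proved equidistribution on the modular surface, and their
method extends to the level aspect \cite{Nel,NPS}. It depends on Fourier expansions
at a cusp and on triple product $L$-functions. The results we know for compact
Shimura curves \cite{Nel2}, for the sphere \cite{BSS} and for Saito--Kurokawa lifts
\cite{JLS} are conditional. For general groups one has bounds for the mass of certain
tubes \cite{SV2}, and non-concentration on subvarieties with small stabilizers
\cite{SS4}.

In this paper we exclude scarring on every null set, using only the Hecke operators.

\subsection{Statement of results}\label{statement}
Let $\GG$ be a connected $\Q$-simple algebraic group of adjoint type. Write
$G=\GG(\R)$, which may be compact, $G^\circ$ for its identity component, and
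$G_p=\GG(\Q_p)$. Fix an open compact subgroup $\Kf<\GG(\Af)$ and put
\[
\tilde X=\GG(\Q)\bs\GG(\A),\qquad X=\tilde X/\Kf .
\]
Thus $X$ is a finite union of quotients of $G^\circ$ by congruence lattices. For
$p>p_0$ the group $K_p=\GG(\Z_p)$ is hyperspecial and contained in $\Kf$. Let
$\cH_p$ be its spherical Hecke algebra. A \emph{Hecke eigenfunction} on $X$ is a
joint eigenfunction of the $\cH_p$ with $p>p_0$.

\begin{thm}\label{main1}
Suppose that $X$ is compact, and let $\phi_j\in L^2(X)$ be any normalized Hecke
eigenfunctions. Then every weak-$*$ limit of the measures $|\phi_j|^2dx$ is
absolutely continuous with respect to $dx$.
\end{thm}

The sequence is allowed to be constant, so in this generality the limit need not be
uniform. The theorem can be restated as a uniform bound.

\begin{cor}\label{null}
Suppose that $X$ is compact and let $C\subset X$ be a compact set of measure zero.
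For every $\eps>0$ there is a neighbourhood $U$ of $C$ such that
$\int_U|\phi|^2dx\le\eps$ for all normalized Hecke eigenfunctions $\phi$.
\end{cor}

We prove a more general result, in which the level may vary and $X$ may have cusps.
Let $\phi_j\in L^2(\tilde X)$ be unit vectors. Call a prime $p>p_0$ \emph{good} if,
for all large $j$, the function $\phi_j$ is $K_p$-invariant and an eigenfunction of
$\cH_p$.

\begin{thm}\label{main2}
Suppose that all but finitely many primes are good, and that the images in $X$ of
the measures $|\phi_j|^2dx$ converge weak-$*$ to $\mu$. Assume at least one of the
following.
\begin{enumerate}[\upshape(a)]
\item $X$ is compact.
\item There is a good prime at which $\GG$ splits and the $\phi_j$ are tempered.
\item $\mu$ is invariant under the identity component $A$ of a maximal $\R$-split
torus of a noncompact simple factor of $G$.
\end{enumerate}
Then $\mu$ is absolutely continuous.
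\end{thm}

An absolutely continuous measure that is invariant under an ergodic flow is uniform.
This gives the following, without the use of any measure classification theorem.

\begin{cor}\label{aque}
Let $K_\infty<G$ be a maximal compact subgroup and $Y=X/K_\infty$. Suppose that $Y$
is compact or that $G$ has real rank one. Let $\phi_j\in L^2(Y)$ be normalized joint
eigenfunctions of the Hecke operators and the invariant differential operators, with
Laplace eigenvalues tending to infinity. Then on each connected component of $Y$,
every weak-$*$ limit of $|\phi_j|^2d\mathrm{vol}$ is a constant multiple of the
Riemannian volume.
\end{cor}

In particular AQUE holds whenever $Y$ is compact and connected, in any rank. The
group considered in \cite{SS4} is adjoint, so the components on hypersurfaces allowed
by Theorems 1 and 2 of that paper do not occur.

\begin{rem}
Theorem \ref{main1} applies to holomorphic eigenforms of growing weight on the compact
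Shimura varieties attached to $\GG$, such as ball quotients of any dimension, and to
Hecke eigenfunctions on compact Lie groups. By Corollary \ref{null} it also applies
to vector-valued forms, whose mass is an average of measures $|\phi|^2dx$.
Theorem \ref{main2}(a) covers forms of prime level tending to infinity. By
Weissauer's proof of the Ramanujan conjecture \cite{Wei}, part (b) covers all
Siegel cusp eigenforms of degree two and full level that are not Saito--Kurokawa
lifts.
\end{rem}

\subsection{Discussion}
\subsubsection{Proof ideas}
Hecke correspondences preserve null sets. The singular part of $\mu$, if nonzero, is
therefore the mass of a Hecke eigenvector in a limiting Hilbert space. It lifts to a
singular measure $\nu$ on $G$ whose class is invariant under $\GG(\Q)$.

We first forget the eigenvector and run a random walk along $\GG(\Q)$-orbits,
reversible with respect to $\nu$. Because translations are isometries, the first $m$
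steps carry only $o(m)$ bits of information about the starting point. It follows that
the overlap of $\nu$ with its translate after $m$ steps is on average $e^{-o(m)}$.
On the other hand, the method of Bourgain and Gamburd \cite{BG} shows that for a
singular measure the overlap is exponentially small, provided that the walk escapes
from proper algebraic subgroups at an exponential rate. So no such walk escapes. By
intersecting stabilizers we deduce that either the action on $(G,\nu)$ is amenable,
or it is induced from one proper $\Q$-subgroup. This step plays the role of the
induction on subvarieties in \cite{SS3,SS4}.

Both alternatives are then excluded at the finite places. In the amenable case the
eigenvector produces a singular measure which is stationary for a Hecke
correspondence, and this is impossible. In the induced case, for a reductive subgroup
$\HH$, we get spherical eigenvectors in representations induced from $\HH(\Q_p)$ which
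concentrate on a single double coset as $p\to\infty$. For a large subgroup such as
$\SO(1,3)\subset\SO(1,4)$, counting returns does not contradict this. We compare
instead the leading terms of the Satake transforms of the two groups, and use the
unitarity of the inducing representation. The argument applies to all reductive
subgroups at once.

\subsubsection{Strengthening the result}
We do not prove equidistribution in the weight or level aspect. For that one would
have to show that the density of the limit is constant, and our argument never uses
that the $\phi_j$ are distinct. The proof gives no rate in Corollary \ref{null}.

On noncompact quotients we say nothing about escape of mass. Hypotheses (b) and (c)
are used only to exclude induction from a rational parabolic subgroup, and we expect
them to be unnecessary.

\subsection{Plan of the paper}
Section \ref{sec:notation} fixes notation and constructs the limiting eigenvector.
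Section \ref{sec:gap} bounds the overlap of a singular measure with its translates,
and Section \ref{sec:structure} derives the two alternatives. We treat them in
Sections \ref{sec:parabolic} and \ref{sec:reductive}, and conclude in Section
\ref{sec:proof}.

The main external input is the product theorem of He and de Saxc\'e. We state it for
$G^\circ$, of dimension $d$, with a left-invariant metric. Here $N(A,r)$ is the least
number of balls of radius $r$ that cover $A$.

\begin{thm}[\cite{HdS}]\label{product}
There is a neighbourhood $U$ of the identity such that for every $\kappa>0$ there is
$\eps_0>0$ for which the following holds when $\delta$ is small. Let $A\subset U$
satisfy:
\begin{enumerate}[\upshape(i)]
\item $N(A,\delta)\le\delta^{-d+\kappa}$;
\item for every proper closed connected normal subgroup $L<G^\circ$ and all
$r\ge\delta$, the image $\bar A$ of $A$ in $G^\circ/L$ has
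$N(\bar A,r)\ge\delta^{\eps_0}r^{-\kappa}$;
\item for every proper closed connected subgroup $L<G^\circ$, some point of $A$ is at
distance greater than $\delta^{\eps_0}$ from $L$.
\end{enumerate}
Then $N(AAA,\delta)\ge\delta^{-\eps_0}N(A,\delta)$.
\end{thm}

\section{Conventions and notation}\label{sec:notation}
\subsection{Groups and measures}
Write $\GQ=\GG(\Q)$, and let $\lieg$ be the Lie algebra of $\GG$, a $\Q$-vector space
of dimension $d$. A basis of $\lieg$ gives an embedding $\GG\subset\SL_d$. An element
of $\GQ$ has \emph{height at most $N$} if its entries can be written over a common
denominator, with numerators and denominator bounded by $N$.

Let $\cS$ be the countable set of $\Q$-subspaces of $\lieg$ other than $0$ and
$\lieg$. Since $\GG$ is $\Q$-simple, the stabilizer $\NN_V$ of $V\in\cS$ is a proper
$\Q$-subgroup. We write $\pi_\cS$ for the representation of $\GQ$ on $\ell^2(\cS)$
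and $\pi_G$ for the left regular representation of $G$.

Fix a left-invariant Riemannian metric on $G$, with positive Laplacian $\Delta$. Let
$B_r$ be the open $r$-ball about the identity and $|A|$ the Haar measure of a set.
The image of a measure or function $\eta$ under inversion is $\check\eta$. A measure
is \emph{singular} if it is carried by a Haar-null set. The overlap of two
probability measures is measured by their Hellinger affinity
\[
\aff(\nu,\nu')=\int\sqrt{d\nu\,d\nu'} .
\]

\subsection{Hecke operators}\label{satake}
We recall some facts about a split reductive group over $\Q_p$ with a hyperspecial
subgroup $K$ of volume one; see \cite{Mac,Gro}. Let $\Lambda$ be the cocharacter
lattice, $\Lambda^+$ the dominant cone, $W$ the Weyl group and $\rho$ the half sum of
the positive roots. Write $\xi^+$ for the dominant conjugate of $\xi\in\Lambda$, and
$\lambda^*=(-\lambda)^+$. The Hecke algebra has the basis
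\[
\tau_\lambda=p^{-\ip{\rho,\lambda}}1_{K\lambda(p)K}\qquad(\lambda\in\Lambda^+).
\]
A $K$-fixed eigenvector in a unitary representation generates an irreducible
representation. The eigenvalue of $\tau$ is $\hat\tau(z)$, where
$\hat\tau\in\C[\Lambda]^W$ is the Satake transform and the Satake parameter $z$ is a
character $\lambda\mapsto z^\lambda$ of $\Lambda$. We always choose $z$ in its
$W$-orbit so that $|z^\alpha|\ge1$ for all positive coroots $\alpha$. Unitarity gives
$\bar z^{-1}\in Wz$, hence $|z^{\lambda^*}|=|z^\lambda|$ for $\lambda\in\Lambda^+$. The
representation is tempered if and only if $z$ is unitary.

Let $V_\lambda$ be the representation of the dual group with highest weight $\lambda$,
and $s_\lambda$ its character. The coefficients of $\hat\tau_\lambda$ are nonnegative,
and by the formula of Lusztig and Kato \cite{Lus,Kat},
\begin{equation}\label{LK}
s_\lambda=\hat\tau_\lambda+\sum_{\lambda'<\lambda}a_{\lambda\lambda'}\hat\tau_{\lambda'},
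\qquad 0\le a_{\lambda\lambda'}\le p^{-1}\dim V_\lambda(\lambda').
\end{equation}
In particular $|\hat\tau_\lambda(z)|\le|z^\lambda|\dim V_\lambda$, and the coefficients
of $\hat\tau_\lambda$ tend to those of $s_\lambda$ as $p\to\infty$.

\subsection{The limiting eigenvector}
Let $\phi_j$ and $\mu$ be as in Theorem \ref{main2}.

\begin{lem}\label{limit}
There are a separable Hilbert space $\cV$, a projection-valued measure $E$ on
$\tilde X$ acting on $\cV$, a vector $\Phi\in\cV$, and for each good $p$ a unitary
representation $R$ of $G_p$ on $\cV$, such that:
\begin{enumerate}[\upshape(1)]
\item $E(\cA)R(g)=R(g)E(\cA g)$ for Borel sets $\cA\subset\tilde X$ and $g\in G_p$;
\item $\Phi$ is a $K_p$-fixed eigenvector of $\cH_p$, tempered if the $\phi_j$ are;
\item $\mu$ is the image in $X$ of the measure $\norm{E(\cdot)\Phi}^2$.
\end{enumerate}
\end{lem}
\begin{proof}
The sequence $(\phi_j)$ defines a vector $\Phi'$ in an ultrapower of $L^2(\tilde X)$,
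on which $C_0(\tilde X)$ acts by multiplication and the $G_p$ act by right
translation. Each Hecke operator is bounded, so its eigenvalues converge along the
ultrafilter and $\Phi'$ satisfies (2). Let $\cV$ be the closed span of the vectors
$fR(g)\Phi'$, with $f\in C_0(\tilde X)$ and $g$ in the group generated by the $G_p$
for good $p$. It is separable, each of these $G_p$ acts continuously on it, and the
spectral theorem gives $E$. Finally let $\Phi=\lim f_n\Phi'$ for an approximate unit
$f_n$ of $C_0(\tilde X)$. The projection $\lim f_n$ commutes with translations, so (2)
and (3) hold.
\end{proof}

Assume $\mu\ne0$. Lift $\mu$ to $\GG(\A)/\Kf$, a countable union of copies of $G$.
Replace the lift by an equivalent probability measure and project it to $G$. We
obtain a measure $\nu_0$ whose class is invariant under left translation by $\GQ$, and
$\mu$ is absolutely continuous if and only if $\nu_0$ is.

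A subset of $G$ is \emph{invariant} if it is Borel and left $\GQ$-invariant. For such
a set $Z$, let $[Z]$ be the image of $Z\times\GG(\Af)$ in $\tilde X$, and put
\[
\Phi_Z=E([Z])\Phi .
\]
The projection $E([Z])$ commutes with $R$. Hence $\Phi_Z$ is an eigenvector with the
same eigenvalues as $\Phi$, and it is nonzero if and only if $\nu_0(Z)>0$. As $\GQ$ is
countable, a map which is equivariant almost everywhere is equivariant on an invariant
conull set.

\section{A spectral gap for singular measures}\label{sec:gap}
In this section we prove the following.

\begin{thm}\label{gap}
For all $c,C>0$ there is $\kappa>0$ with the following property. Let $m\ge1$, and let
$\eta$ be a probability measure on the elements of $\GQ$ of height at most $e^{Cm}$,
such that $\norm{\pi_\cS(\eta)}\le e^{-cm}$ and $\pi_G(\eta)$ is a positive operator.
Then every compactly supported singular probability measure $\nu$ on $G$ satisfies
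\[
\sum_\gamma\eta(\gamma)\aff(\nu,\gamma\nu)\le e^{-\kappa m}.
\]
\end{thm}

The proof follows the scheme of Bourgain--Gamburd \cite{BG}, as developed by
Benoist--de Saxc\'e \cite{BdS} and in the restricted spectral gap theorem of
Boutonnet--Ioana--Salehi Golsefidy \cite{BISG}. We give the details because we need
semisimple groups, and a constant $\kappa$ that does not depend on $\eta$ or $m$.

\subsection{Escape from subgroups}
\begin{lem}\label{escape}
There is $C_1$, depending only on $\GG$ and $C$, such that for $\eta$ as in Theorem
\ref{gap}, every connected Lie subgroup $L\ne G^\circ$, every $x\in G$ and all $n\ge1$,
\[
\eta^{*n}(xLB_r)\ll e^{cm}r^{c/C_1}\qquad(e^{-C_1mn}\le r\le1).
\]
\end{lem}
\begin{proof}
Decompose the exterior algebra of $\lieg_{\bar\Q}$ into irreducible representations,
and fix a basis of each. Then $L$ stabilizes a complex line $\ell$ in a summand $W$ of
dimension greater than one. Indeed, if $\Lie L$ is not an ideal we project its
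Pl\"ucker vector to a nontrivial summand, and if it is an ideal then $L$ acts trivially
on some simple ideal of $\lieg_\C$. With $k=(\dim W)^2$, put
\[
q(\gamma_1,\dots,\gamma_k)=\min_{\norm w=\norm{w'}=1}\
\sum_i\norm{\gamma_i^{-1}w'\wedge w}^2 .
\]
By quantifier elimination the graph of $q$ is described by sign conditions on finitely
many integer polynomials. So each value $q(\gamma_1,\dots,\gamma_k)$ is a root of a
nonzero specialization of one of them. If the $\gamma_i$ have height at most $N\ge2$,
it follows that $q=0$ or $q\ge N^{-O(1)}$.

Let $\Sigma$ be the set of elements of height at most $N$ in $xLB_r$. For
$\gamma\in\Sigma$ the line $\gamma^{-1}x\ell$ is within $O(r)$ of $\ell$, so
$q\le r^2N^{O(1)}$ on $\Sigma^k$. Hence there is $C_0$ such that $q$ vanishes on
$\Sigma^k$ if $r\le N^{-C_0}$. Apply this to a tuple whose inverses have the same span
in $\End W$ as $\Sigma^{-1}$. We find that $\Sigma$ lies in one left coset of the
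stabilizer in $\GQ$ of a line, a subgroup which is not Zariski dense. If this subgroup
is infinite, it fixes the Lie algebra of its Zariski closure, which belongs to $\cS$.
If it is finite, its order is bounded by Minkowski's theorem. In both cases $\Sigma$ is
covered by $O(1)$ sets of the form $\{\gamma:\gamma V=V'\}$ with $V,V'\in\cS$. Such a set
has $\eta^{*n'}$-measure $\ip{\pi_\cS(\eta)^{n'}\delta_V,\delta_{V'}}\le e^{-cmn'}$.

Now put $C_1=C_0(C+\log d)$ and $n'=\lfloor\log(1/r)/C_1m\rfloor\le n$. We may assume
$n'\ge1$. The support of $\eta^{*n'}$ has height at most $N=e^{(C+\log d)mn'}$, and
$r\le N^{-C_0}$. This gives the bound for $\eta^{*n'}$. It is uniform in $x$, so it
persists under convolution on the left by $\eta^{*(n-n')}$.
\end{proof}

\subsection{Matrix coefficients at high frequency}
\begin{lem}\label{mixing}
Let $\cK\subset G$ be compact. Let $f,f'$ be smooth functions supported in $\cK$, of
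$L^2$-norm at most one, with $f=T^{-2}\Delta f'$ for some large $T$. Then
\[
\int_G|\ip{\pi_G(g)f,f}|^2dg\ll_\cK T^{-1/4}.
\]
\end{lem}
\begin{proof}
Choose a basis $X_1,\dots,X_d$ of $\lieg_\R$ such that each $X_i$ either lies in a copy
of $\mathfrak{su}(2)$ or satisfies $[Y_i,X_i]=X_i$ for some $Y_i$. This is possible
because such elements form an $\Ad$-invariant set that meets every simple ideal
nontrivially. We claim that if the spectral measure of $v$ for the group $\exp(\R X_i)$
is carried by $|\xi|\ge\xi_0$, then
\begin{equation}\label{high}
\int_{\cK\cK^{-1}}|\ip{gv,w}|^2dg\ll\xi_0^{-1}\norm v^2\norm w^2 .
\end{equation}
By Fubini's theorem it suffices to prove this, for all $w$, with the integral taken
against some fixed compactly supported probability measure. In the first case take the
Haar measure of $\mathrm{SU}(2)$. Only representations of dimension $\gg\xi_0$ occur in
$v$, and the claim follows from Schur orthogonality. In the second case take the law of
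$\exp(sX_i)\exp(tY_i)$ with $s,t$ uniform in $[0,1]$. Let $e_k$ be the spectral
projection of $X_i$ to $[k,k+1)$. Majorizing $1_{[0,1]}$ by a function with compactly
supported Fourier transform gives
\[
\int_0^1|\ip{\exp(sX_i)v',w}|^2ds\ll\sum_k\norm{e_kv'}^2\norm{e_kw}^2 .
\]
Since $\exp(tY_i)$ dilates the spectrum, we have
$\int_0^1\norm{e_k\exp(tY_i)v}^2dt\ll\xi_0^{-1}\norm v^2$ for each $k$. This proves
\eqref{high}.

Let $Q_i$ be the average of $\pi_G(\exp sX_i)$ against a smooth bump of width
$r=T^{-1/2}$, and write
\[
f=Q_d\cdots Q_1f+\sum_i(1-Q_i)Q_{i-1}\cdots Q_1f .
\]
The operator $Q_d\cdots Q_1$ is left convolution with a function whose derivatives of
order at most two have $L^1$-norm $O(r^{-2})$. It commutes with $\Delta$, which on a
compact set is a combination of right-invariant operators with bounded coefficients.
So the first term has norm $O(T^{-2}r^{-2})=O(T^{-1})$. Take $\xi_0=T^{1/4}$. The
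$i$th summand differs by $O(r\xi_0)=O(T^{-1/4})$ from a vector to which \eqref{high}
applies. The lemma follows, since the integrand vanishes outside $\cK\cK^{-1}$.
\end{proof}

\subsection{Flattening}
We use two results from \cite{Tao} about open precompact subsets of a unimodular group.
The first is Ruzsa's inequality $|AC^{-1}||B|\le|AB^{-1}||BC^{-1}|$. The second is the
Balog--Szemer\'edi--Gowers theorem \cite[Thm.\ 5.4]{Tao}. It implies that if $K\ge2$ and
$\norm{1_A*1_B}_2^2\ge K^{-1}|A|^{3/2}|B|^{3/2}$, then there are a symmetric open set
$H$ and an element $y$ with $|H^8|\le K^{O(1)}|B|$ and $|B\cap Hy|\ge K^{-O(1)}|B|$.

\begin{prop}\label{flat}
For every $\kappa_1\in(0,1)$ there is $\eps>0$ such that the following holds for each
compact $\cK\subset G$ and all sufficiently small $\delta$. Let
$\varphi\colon G\to[0,1]$ be a continuous positive definite function supported in
$\cK$, with $\int\varphi\le\delta^{\kappa_1}$ and
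$|\varphi(gb)-\varphi(g)|\le\delta^{\kappa_1}$ for $g\in G$, $b\in B_\delta$. Let $\eta$
be a probability measure with
\begin{equation}\label{nonconc}
\eta(xLB_r)\le\delta^{-\eps}r^{\kappa_1}
\end{equation}
for all $x\in G$, $\delta\le r\le1$ and connected Lie subgroups $L\ne G^\circ$. Then
$\int\varphi\,d\eta\le\delta^\eps$.
\end{prop}
\begin{proof}
Let $\eps_1>0$ be small in terms of $\kappa_1$, and put $J=\lceil d/\eps_1\rceil$ and
$\eps=2^{-J-2}\eps_1$. The symbols $\lesssim$ and $\approx$ will hide factors
$\delta^{-O(\eps_1)}$. Suppose that $\int\varphi\,d\eta>\delta^\eps$.

Cover $\cK$ by boundedly many balls of a small fixed radius. The normalized restriction
$\eta_0$ of $\eta$ to one of them has $\int\varphi\,d\eta_0\gg\delta^\eps$ and
$\eta_0(xLB_r)\lesssim r^{\kappa_1}$. Put $\eta_{j+1}=\check\eta_j*\eta_j$. These
measures also satisfy $\eta_j(xLB_r)\lesssim r^{\kappa_1}$. For $1\le j\le J+1$ they are
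supported as near the identity as we wish. Positive definiteness gives
$\int\varphi\,d\eta_{j+1}\ge(\int\varphi\,d\eta_j)^2$, so
$\int\varphi\,d\eta_j\ge\delta^{\eps_1}$ in this range.

Let $h_j=\eta_j*1_{B_\delta}/|B_\delta|$. Since
$\delta^{\eps_1}-\delta^{\kappa_1}\le\int\varphi h_j\le\delta^{\kappa_1/2}\norm{h_j}_2$,
we have
\[
\delta^{-\kappa_1/2}\lesssim\norm{h_j}_2\ll\delta^{-d/2}.
\]
Hence $\norm{h_{j+1}}_2\ge\delta^{\eps_1}\norm{h_j}_2$ for some $1\le j\le J$, which we
fix.

Partition $G$ into cells of diameter at most $\delta$, each containing a ball of radius
$\delta/4$. Let $A_i$ be the open $C_2\delta$-neighbourhood of the union of the cells
with $\eta_j$-mass in $(2^{-i-1},2^{-i}]$, where $C_2$ is a large constant, and put
$u_i=2^{-i}\delta^{-d}1_{A_i}$. Then $\norm{u_i}_1\ll1$ and
$\norm{u_i}_2\ll\norm{h_j}_2$. Cells of mass at most $\delta^{2d}$ contribute
$O(\delta^{d/2})$ to $\norm{h_{j+1}}_2$. The rest of $h_{j+1}$ is bounded pointwise by a
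constant times $\sum\check u_i*u_{i'}$, where $i,i'\ll\log(1/\delta)$. So some pair has
$\norm{\check u_i*u_{i'}}_2\gtrsim\norm{h_j}_2$. Young's inequality now shows that $u_i$
and $u_{i'}$ both have $L^1$-norm $\approx1$ and $L^2$-norm $\approx\norm{h_j}_2$.
Therefore
\[
|A_i|\approx|A_{i'}|\approx\norm{h_j}_2^{-2}\lesssim\delta^{\kappa_1},\qquad
\norm{1_{A_i^{-1}}*1_{A_{i'}}}_2^2\gtrsim|A_{i'}|^3 .
\]

Take $H$ and $y$ from the Balog--Szemer\'edi--Gowers theorem, choose
$a\in A_{i'}\cap Hy$, and put $A=a^{-1}(A_{i'}\cap Hy)$. Then $A$ lies in
$y^{-1}H^2y$ and in the neighbourhood $U$ of Theorem \ref{product}, and
$|A|\approx|AB_\delta|\approx|A_{i'}|$. Ruzsa's inequality gives
\[
|A^3B_\delta||A|\le|A^3A^{-1}||AB_\delta|\le|H^8||AB_\delta|\lesssim|A|^2 .
\]
Thus $N(A^3,\delta)\lesssim N(A,\delta)\lesssim\delta^{-d+\kappa_1}$. Counting cells, we
also find for $r\ge\delta$ that
\[
|A\cap xLB_r|\lesssim|A|\,\eta_j(axLB_{r+O(\delta)})\lesssim|A|\,r^{\kappa_1}.
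\]
If $\eps_1$ is small enough, $A$ satisfies the hypotheses of Theorem \ref{product} with
$\kappa=\kappa_1/2$ and violates its conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\eps$ be given by Proposition \ref{flat} for $\kappa_1=\min(c/C_1,1/9)$, and put
$\kappa=\eps C_1/4$. Let $F\in L^2(G)$ be a unit vector supported in a fixed compact set.
Let $\Pi_k$ be the spectral projection of $\sqrt\Delta$ to $[2^k,2^{k+1})$. For large $k$
put
\[
T=2^k,\qquad\delta=T^{-2},\qquad n=\lceil\log(1/\delta)/C_1m\rceil .
\]
Fix an even Schwartz function $\psi$ with compactly supported Fourier transform, with no
zero in $[1,2]$, and with $(1+s^2)|\psi(s)|\le1$. Put $f'=\psi(\sqrt\Delta/T)F$ and
$f=T^{-2}\Delta f'$. By finite propagation speed these functions are supported in a
fixed compact set, and $\norm{\nabla f}_2\ll T$. The positive definite function
$\varphi(g)=|\ip{\pi_G(g)f,f}|^2$ therefore varies by $O(\delta^{1/2})$ on
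$\delta$-balls. By Lemma \ref{mixing} its integral is $O(\delta^{1/8})$. By Lemma
\ref{escape}, $\eta^{*n}$ satisfies \eqref{nonconc} once $k$ is large in terms of $m$.
Hence
\[
\ip{\pi_G(\eta)^nf,f}\le\Bigl(\int\varphi\,d\eta^{*n}\Bigr)^{1/2}\le\delta^{\eps/2}.
\]
As $\pi_G(\eta)$ is positive and commutes with $\Delta$, it follows that
$\ip{\pi_G(\eta)^n\Pi_kF,F}\ll\delta^{\eps/2}$. For $s\ge0$ and $a=e^{-\kappa m}$ we have
$s\le a+a^{1-n}s^n\le a+\delta^{-\eps/4}s^n$. Apply this to $\pi_G(\eta)$ and sum over
$k\ge k_0$. Writing $\Pi=1-\sum_{k\ge k_0}\Pi_k$, we get
\begin{equation}\label{ess}
\ip{\pi_G(\eta)F,F}\le e^{-\kappa m}+\norm{\Pi F}^2+O(2^{-\eps k_0/2}).
\end{equation}

Take $F=F_r=(\nu*1_{B_r}/|B_r|)^{1/2}$. By Cauchy--Schwarz, convolution does not decrease
affinity, so $\ip{\pi_G(\gamma)F_r,F_r}\ge\aff(\nu,\gamma\nu)$. Since $\nu$ is singular,
$F_r\to0$ almost everywhere as $r\to0$, and hence weakly. The operator $\Pi$ is compact
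on functions with a fixed compact support, so $\norm{\Pi F_r}\to0$. Let $r\to0$ and then
$k_0\to\infty$ in \eqref{ess}.
\end{proof}

\section{The structure of singular measures}\label{sec:structure}
Throughout this section $\nu$ is a singular probability measure on $G$ whose class is
$\GQ$-invariant.

\begin{defn}
Let $\Omega$ be a countable $\GQ$-set and $Z\subset G$ an invariant set. A \emph{Reiter
sequence} for $\Omega$ over $Z$ is a sequence of measurable maps
$\theta_n\colon Z\to\Prob(\Omega)$ such that
$\norm{\theta_n(\gamma x)-\gamma\theta_n(x)}_1\to0$ in $\nu$-measure for each
$\gamma\in\GQ$.
\end{defn}

\subsection{Reversible random walks}
Put $\nu_\gamma=\min(\nu,\gamma^{-1}\nu)$. This measure is equivalent to $\nu$, and
$\gamma\nu_\gamma=\nu_{\gamma^{-1}}$. Let $S\subset\GQ\smallsetminus\{1\}$ be finite and
symmetric, and let $A\subset G$ be a bounded Borel set with $\nu(A)>0$. For $q=1,2$ and
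$f\colon A\to\ell^q(\cS)$ define
\[
\cD_A^q(f)=\sum_{\gamma\in S}\int_{A\cap\gamma^{-1}A}
\norm{f(\gamma x)-\gamma f(x)}_q^q\,d\nu_\gamma(x).
\]

\begin{lem}\label{nogap}
The infimum of $\cD_A^2$ over the unit vectors of $L^2(A,\nu;\ell^2(\cS))$ is zero.
\end{lem}
\begin{proof}
Consider the Markov chain on $A$ that moves from $x$ to $\gamma x$, for $\gamma\in S$,
with probability
\[
P(x,\gamma)=\frac{1_A(\gamma x)}{2|S|}\,\frac{d\nu_\gamma}{d\nu}(x),
\]
and stays at $x$ with the remaining probability $P(x,1)\ge\frac12$. It is reversible for
$\nu_A=\nu|_A/\nu(A)$. Start it from $x_0\sim\nu_A$, write $x_i=\gamma_ix_{i-1}$, and let
$\eta_m$ be the law of $\gamma_m\cdots\gamma_1$. This measure is symmetric, and its
support has height $e^{O(m)}$.

For a unitary representation $\pi$ of $\GQ$, the operator
\[
\mathcal P_\pi f(x)=\sum_\gamma P(x,\gamma)\pi(\gamma)^{-1}f(\gamma x)
\]
on $L^2(A,\nu;\pi)$ is self-adjoint, with $0\le\mathcal P_\pi\le1$. The compression of
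$\mathcal P_\pi^m$ to the constant functions is $\pi(\eta_m)$, so $\pi_G(\eta_m)$ is
positive. For $\pi=\pi_\cS$ we have $\ip{(1-\mathcal P_\pi)f,f}=\cD_A^2(f)/4|S|$. If the
lemma fails, then $\norm{\pi_\cS(\eta_m)}\le e^{-cm}$ for some $c>0$, and Theorem
\ref{gap} gives $\kappa>0$ with
\begin{equation}\label{upper}
\sum_\gamma\eta_m(\gamma)\aff(\nu_A,\gamma\nu_A)\le e^{-\kappa m}\qquad(m\ge1).
\end{equation}

We bound this sum from below. For a path $\omega=(\gamma_1,\dots,\gamma_m)$ let
$g_\omega=\gamma_m\cdots\gamma_1$, and let
$\omega'=(\gamma_m^{-1},\dots,\gamma_1^{-1})$ be the reversed path. Let $P_\omega(x)$ be
the probability of $\omega$ when $x_0=x$, and $\bar P_\omega=\int P_\omega\,d\nu_A$. By
reversibility $g_\omega$ maps $P_\omega\nu_A$ to $P_{\omega'}\nu_A$. Hence
\[
\aff(\nu_A,g_\omega\nu_A)\ge
\int\frac{P_\omega(x)\,d\nu_A(x)}{\sqrt{P_\omega(x)P_{\omega'}(g_\omega x)}} .
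\]
Multiply by $\bar P_\omega$ and sum over $\omega$. By Jensen's inequality and
reversibility, the left side of \eqref{upper} is at least
\[
\Ex\,\frac{\bar P_\omega}{\sqrt{P_\omega(x_0)P_{\omega'}(x_m)}}\ge e^{-I_m},
\qquad I_m=\Ex\log\frac{P_\omega(x_0)}{\bar P_\omega}.
\]

It remains to show that $I_m=o(m)$. This is a form of the classical fact that an
isometric extension adds no entropy. Given $\eps>0$, mix $P$ with the uniform
distribution on $S\cup\{1\}$ and approximate in measure. This gives continuous, strictly
positive transition probabilities $Q(x,\gamma)$ on $G$ with
\[
\Ex\log\frac{P(x_0,\gamma_1)}{Q(x_0,\gamma_1)}\le\eps .
\]
Choose $r$ so that each $\log Q(\cdot,\gamma)$ varies by at most $\eps$ on the $r$-balls
centred in $A$, and cover $A$ by $r$-balls with centres $y_1,\dots,y_k$. Define
$Q_\omega$ in the same way as $P_\omega$, and put
$\bar Q_\omega=\frac1k\sum_iQ_\omega(y_i)$, a probability distribution on paths. Left
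translations are isometries, so two trajectories with the same increments stay at a
constant distance. Thus $\bar Q_\omega\ge k^{-1}e^{-\eps m}Q_\omega(x_0)$ almost surely.
By Gibbs' inequality and stationarity,
\[
I_m\le\Ex\log\frac{P_\omega(x_0)}{\bar Q_\omega}\le\log k+2\eps m .
\]
This contradicts \eqref{upper} when $2\eps<\kappa$ and $m$ is large.
\end{proof}

The almost invariant vectors just found may live on small sets. We assemble them by an
exhaustion of the kind used in \cite{BLS}.

\begin{lem}\label{reiter}
There is a Reiter sequence for $\cS$ over $G$.
\end{lem}
\begin{proof}
Fix $S$ and $\eps>0$. Given $A$, square the absolute values of the coordinates of a
function from Lemma \ref{nogap}. By Cauchy--Schwarz we obtain a nonzero $f\ge0$ with
$\cD_A^1(f)\le\frac\eps3\int_A\norm{f(x)}_1d\nu$. Write $f(x)=n(x)\theta(x)$ with
$\theta(x)\in\Prob(\cS)$. For probability vectors $\theta,\theta'$ and $n,n'\ge0$,
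\[
\int_0^\infty\norm{1_{n>s}\theta-1_{n'>s}\theta'}_1ds
=\min(n,n')\norm{\theta-\theta'}_1+|n-n'|\le3\norm{n\theta-n'\theta'}_1 .
\]
So some level set $A'=\{n>s\}$ has positive measure and
$\cD_A^1(1_{A'}\theta)\le\eps\nu(A')$.

Start with a compact set $A_0$, remove such a subset $A'$, and repeat with the remainder
in place of $A$, taking intersections at limit ordinals. At some countable stage only a
null set is left. The maps on the removed pieces combine to give
$\theta\colon A_0\to\Prob(\cS)$. A pair $(x,\gamma x)$ joining two different pieces
contributes at most $2$ to $\cD_{A_0}^1(\theta)$, and it contributed $1$ when the earlier
piece was removed. Hence $\cD_{A_0}^1(\theta)\le2\eps$. Now let $S$ and $A_0$ exhaust
$\GQ\smallsetminus\{1\}$ and $G$, and let $\eps\to0$.
\end{proof}

\subsection{Intersections of stabilizers}
\begin{prop}\label{dichotomy}
There is an invariant set $Z$ with $\nu(Z)>0$ for which one of the following holds.
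\begin{enumerate}[\upshape(I)]
\item Some $\GQ$-set with finite stabilizers has a Reiter sequence over $Z$.
\item There is a measurable $\GQ$-equivariant map $V\colon Z\to\cS$. Moreover, if right
translation by $a\in G$ preserves the class of $\nu$, then $xa\in Z$ and $V(xa)=V(x)$ for
almost all $x\in Z$.
\end{enumerate}
\end{prop}
\begin{proof}
For a finite tuple $\omega$ of elements of $\cS$, let $\mathfrak n_\omega\subset\lieg$ be
the Lie algebra of its stabilizer in $\GG$. Let $\Omega_e$ be the set of tuples with
$\dim\mathfrak n_\omega\le e$. Take $e$ minimal such that $\Omega_e$ has a Reiter
sequence over some set of positive measure. By Lemma \ref{reiter}, $e<d$. Such sets are
closed under countable unions, so there is a largest one, $Z$, up to null sets. If $e=0$
we are in case (I), so suppose $e>0$.

Let $\theta_n,\theta_n'$ be any two Reiter sequences for $\Omega_e$ over $Z$. Push
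$\theta_n(x)\otimes\theta_n'(x)$ forward by concatenation of tuples, and let $\zeta_n(x)$
be the restriction of the result to $\Omega_{e-1}$. The maps $\zeta_n$ are asymptotically
equivariant in $L^1(\nu)$. We claim that their masses $q_n(x)$ tend to zero in measure.
Otherwise, by Mazur's lemma, convex combinations of tails of the sequence have masses
converging in $L^2(\nu)$ to some $q\ne0$. These combinations are still asymptotically
equivariant. So $q$ is invariant, and after normalizing them we obtain a Reiter sequence
for $\Omega_{e-1}$ over $\{q>0\}$. This contradicts the choice of $e$.

The claim says that independent samples $\omega\sim\theta_n(x)$ and
$\omega'\sim\theta_n'(x)$ have, with probability tending to one, the same Lie algebra, of
dimension $e$. Thus the laws of $\mathfrak n_\omega$ and $\mathfrak n_{\omega'}$ are
asymptotically concentrated at one common point. Let $V_n(x)$ be the most likely value of
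$\mathfrak n_\omega$. Applying the claim to pairs of subsequences of $\theta_n$ shows that
$V_n$ is Cauchy in measure. Its limit $V$ is equivariant, takes values in $\cS$ because
$0<e<d$, and does not depend on the Reiter sequence. The last assertion follows, since
$x\mapsto\theta_n(xa)$ is a Reiter sequence over $Za^{-1}$.
\end{proof}

\section{Parabolic subgroups}\label{sec:parabolic}
We return to the eigenvector $\Phi$ and the measure $\nu_0$ of Section
\ref{sec:notation}.

\begin{prop}\label{flags}
Let $p$ be a good prime at which $\GG$ splits, and $P<G_p$ a proper parabolic subgroup.
Let $Z$ be an invariant Haar-null set with $\nu_0(Z)>0$. If $P$ is a Borel subgroup, or if
$\Phi$ is tempered at $p$, then there is no measurable $\GQ$-equivariant map
$\beta\colon Z\to\Prob(G_p/P)$.
\end{prop}
\begin{proof}
Suppose that $\beta$ exists. For $y=\GQ g\in[Z]$ let $\beta_y$ be the image of
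$\beta(g_\infty)$ under $hP\mapsto Ph^{-1}g_p$. This is a well-defined
$G_p$-equivariant family of measures on $P\bs G_p$. Write
$E([Z])\cV=\int^\oplus\cV_y$ and embed it in $\cV'=\int^\oplus\cV_y\otimes L^2(\beta_y)$.
The representation $R$ and the measure $E$ extend to $\cV'$. This space also carries a
covariant projection-valued measure $E'$ on $P\bs G_p$ that commutes with $E$.

Let $\pi\subset\cV'$ be the irreducible representation generated by $\Phi_Z$. By Mackey's
imprimitivity theorem \cite{Mack}, $\cV'$ is induced from $P$. If $P$ is a Borel subgroup
then it is amenable, so $\cV'$ is tempered. Thus $\pi$ is tempered in either case.

We may assume that $P$ is standard. Let $N$ be its unipotent radical, $\bar N$ the
opposite radical and $I<K_p$ the standard Iwahori subgroup. Let $t=\lambda(p)$, where
$\lambda$ is a dominant cocharacter defining $P$. With $N_0=N\cap I$ and
$\bar N_0=\bar N\cap I$,
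\[
ItI=\bigsqcup_{u\in N_0/tN_0t^{-1}}utI,\qquad
It^{-1}I=\bigsqcup_{\bar u\in\bar N_0/t^{-1}\bar N_0t}\bar ut^{-1}I ,
\]
and both unions have $D=p^{2\ip{\rho,\lambda}}$ terms. On $I$-fixed vectors consider the
mutually adjoint operators
\[
U=D^{-1/2}\sum_uR(ut),\qquad U^*=D^{-1/2}\sum_{\bar u}R(\bar ut^{-1}).
\]
The eigenvalues of $U$ on the finite-dimensional space $\pi^I$ are values of Weyl
conjugates of the Satake parameter \cite[\S2]{Cas}. They therefore have absolute value
one.

Let $O=P\bs PI=P\bs P\bar N_0$ and $Q=E'(O)$. Since $Out=Ot\subset O$, we have $QU=QUQ$.
If $\Psi=Q\Psi$ is $I$-fixed, the summands of $U^*\Psi$ are supported on the sets
$Ot\bar u^{-1}$, which partition $O$. In particular $\norm{U^*\Psi}=\norm\Psi$.

The $K_p$-translates of $O$ cover $P\bs G_p$, so $Q\Phi_Z\ne0$. The nonzero space $Q\pi^I$
is stable under $QU$, which acts on it as a quotient of $U$. It therefore contains a unit
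vector $\Psi$ with $QU\Psi=c\Psi$ and $|c|=1$. Then $\ip{U^*\Psi,\Psi}=\bar c$, which
forces $U^*\Psi=\bar c\Psi$.

The probability measure $m=\norm{E(\cdot)\Psi}^2$ is $I$-invariant and carried by $[Z]$.
Because the summands of $U^*\Psi$ have disjoint supports for $E'$,
\[
m(\cA)=\norm{E(\cA)U^*\Psi}^2=D^{-1}\sum_{\bar u}m(\cA\bar ut^{-1}).
\]
Hence $\int f\,dm=\int Mf\,dm$ for bounded $I$-invariant functions $f$ on $\tilde X$,
where $Mf(y)=\int_If(ykt)\,dk$.

Let $f\in C_c^\infty(X)$. By the mean ergodic theorem the Ces\`aro means of $M^nf$
converge in $L^2(\tilde X)$ to a function $f_\infty=Mf_\infty$. As $M$ commutes with $G$,
these means and their derivatives are uniformly bounded. The convergence is therefore
locally uniform, and $\int f\,dm=\int f_\infty\,dm$. Now $M$ is translation by $t$
followed by an orthogonal projection, so $f_\infty$ is $t$-invariant. By Mautner's lemma
it is invariant under the normal subgroup of $G_p$ generated by $N$ and $\bar N$. Since
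$\GG$ is $\Q$-simple, strong approximation for its simply connected cover
\cite[Thm.\ 7.12]{PR} shows that $f_\infty$ is $G^\circ$-invariant.

The map $f\mapsto f_\infty$ commutes with $G^\circ$. We conclude that the image of $m$ in
$X$ is $G^\circ$-invariant. This is impossible, since it is carried by a null set.
\end{proof}

\section{Reductive subgroups}\label{sec:reductive}
\subsection{A bound for unitary parameters}
The next lemma is the spherical case of the ``fundamental parallelepiped'' bound, and is
known; see \cite{Ciu,JLLM} for its history and for more general statements. We recall the
proof.

\begin{lem}\label{fpp}
Let $y$ be the Satake parameter of an irreducible unitary spherical representation of a
split reductive group over $\Q_p$. Then $|y^\beta|\le p$ for every simple coroot $\beta$.
\end{lem}
\begin{proof}
Let $M$ be the standard Levi subgroup whose simple coroots are those with
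$|y^\beta|\le p$, and suppose that it is proper. For $s\ge0$ put
$y_s^\xi=y^\xi p^{s\ip{\rho-\rho_M,\xi}}$. Every positive coroot $\beta$ outside $M$ has
$|y_s^\beta|>p$, so the corresponding rank-one intertwining operator is an isomorphism.
Factoring the long intertwining operator, we see that the irreducible spherical
representation with parameter $y_s$ is the full representation induced from the spherical
representation of $M$ with that parameter.

Choose $w\in W$ with $wy=\bar y^{-1}$. Then $w\in w_0W_M$, and $-w_0$ preserves the simple
coroots of $M$. Hence $wy_s=\bar y_s^{-1}$ for all $s$. We thus have a continuous family of
irreducible Hermitian representations on a fixed space. The signature on each $K$-type is
constant, so all of them are unitary. This is impossible for large $s$, because unitary
parameters are bounded.
\end{proof}

\subsection{Eigenvectors in induced representations}
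Let $\HH\subsetneq\GG$ be a connected reductive $\Q$-subgroup and $H_p=\HH(\Q_p)$. Fix
maximal $\Q$-tori $\TT_H\subset\TT$ of $\HH$ and $\GG$, and a number field $F$ over which
they split. For large primes $p$ that split completely in $F$, the facts of Section
\ref{satake} apply to $(G_p,K_p,\TT)$ and to $(H_p,H_p\cap K_p,\TT_H)$, with lattices
$\Lambda_H\subset\Lambda$ and root data that do not depend on $p$. We mark the objects
attached to $\HH$ with the letter $H$. Normalize the invariant measure on $H_p\bs G_p$ so
that $H_p\bs H_pK_p$ has mass one.

\begin{prop}\label{local}
There is $\eps>0$ such that for all large $p$ that split completely in $F$, all unitary
representations $\sigma$ of $H_p$, and all $K_p$-fixed eigenvectors
$f\in\Ind_{H_p}^{G_p}\sigma$ of $\cH_p$,
\[
\norm{f(1)}^2\le(1-\eps)\norm f^2 .
\]
\end{prop}
\begin{proof}
Suppose not. Then there is a sequence of primes $p\to\infty$, with unit eigenvectors $f$
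such that $\norm{f(1)}\to1$. We pass to subsequences freely. Disintegrating $\sigma$ into
irreducibles disintegrates $f$ into eigenvectors, and some of these have at least as large
a ratio $\norm{f(1)}/\norm f$. So we may assume that $\sigma$ is irreducible. It is then
spherical. Let $y$ be its Satake parameter, and $z$ that of $f$.

Let $f_0$ be the restriction of $f$ to $H_pK_p$, rescaled to have norm one, and put
$\ell(\tau)=\ip{\tau f_0,f_0}$. This is the integral over $H_p$ of $\tau$ against the
spherical function of $\sigma$. Hence
\begin{equation}\label{ell}
\ell(\tau_\lambda)=\sum_{\xi\in\Lambda_H^+\cap W\lambda}
p^{\ip{\rho_H,\xi}-\ip{\rho,\lambda}}\,\hat\tau^H_\xi(y).
\end{equation}

\emph{Step 1: comparison with the eigenvalues.}
Let $M\ge0$ be the least number, depending on $p$, for which
\[
r_p(\xi)=\frac{p^{\ip{\rho_H,\xi}-\ip{\rho,\xi^+}}y^\xi}{z^{\xi^+}}
\quad\text{satisfies}\quad
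|r_p(\xi)|\le e^{M\ip{\rho,\xi^+}}\quad(\xi\in\Lambda_H^+).
\]
Both sides of this inequality are multiplicative on each of the finitely generated
monoids $\Lambda_H^+\cap w\Lambda^+$. So $M$ is finite, and if $M>0$ then equality holds
at one of finitely many nonzero generators.

Put $\omega(\lambda)=|z^\lambda|e^{M\ip{\rho,\lambda}}$. This function is multiplicative,
increasing for the dominance order, and invariant under $\lambda\mapsto\lambda^*$. By
\eqref{ell}, $|\ell(\tau_\lambda)|$ is at most $\omega(\lambda)$ times a fixed polynomial
in $\lambda$. Let $\mathfrak m$ be the spectral measure of $f_0$ for $\cH_p$, so that
$\ell(\tau)=\int\hat\tau\,d\mathfrak m$. By \eqref{LK}, $(s_\lambda s_{\lambda^*})^n$ is a
nonnegative combination of the $\hat\tau_{\lambda'}$ with
$\lambda'\le n(\lambda+\lambda^*)$, whose coefficients sum to at most
$(\dim V_\lambda)^{2n}$. Therefore
\[
\int|s_\lambda|^{2n}d\mathfrak m\ll_\lambda
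n^{O(1)}\bigl(\omega(\lambda)\dim V_\lambda\bigr)^{2n}.
\]
Letting $n\to\infty$ shows that $|s_\lambda|\le\omega(\lambda)\dim V_\lambda$ on the
support of $\mathfrak m$. By \eqref{LK} again,
$|\hat\tau_\lambda|\ll_\lambda\omega(\lambda)$ there. Since $\mathfrak m$ gives mass at
least $|\ip{f,f_0}|^2=1-o(1)$ to the point $z$, we obtain for each fixed $\lambda$
\begin{equation}\label{compare}
\hat\tau_\lambda(z)=\ell(\tau_\lambda)+o(\omega(\lambda)).
\end{equation}

\emph{Step 2: leading terms.}
We may assume that $z^{-\alpha}\to b_\alpha$ for each simple coroot $\alpha$ of $\GG$, and
that $y^{-\beta}\to c_\beta$ for each simple coroot $\beta$ of $\HH$. Then the limits
\[
\mathcal E(\lambda)=\lim z^{-\lambda}\hat\tau_\lambda(z),\qquad
\mathcal E_H(\xi)=\lim y^{-\xi}\hat\tau^H_\xi(y)
\]
exist for $\lambda\in\Lambda^+$ and $\xi\in\Lambda_H^+$. Let
$\Sigma=\{\alpha:b_\alpha\ne0\}$, and choose a character $\tilde z$ of $\Lambda$ with
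$\tilde z^{-\alpha}=b_\alpha$ for $\alpha\in\Sigma$. Only the weights of $V_\lambda$ in
$\lambda+\Z\Sigma$ survive in the limit. So
$\mathcal E(\lambda)=\tilde z^{-\lambda}s^\Sigma_\lambda(\tilde z)$, where
$s^\Sigma_\lambda$ is the irreducible character, of highest weight $\lambda$, of the Levi
subgroup of the dual group defined by $\Sigma$.

Weyl's character formula, with l'H\^opital's rule if $\tilde z$ is singular, extends
$\mathcal E$ to an \emph{exponential polynomial} on $\Lambda$, that is, a finite sum of
characters multiplied by polynomials. Write $\alpha^\vee$ for the root of $\GG$
corresponding to the coroot $\alpha$. The same formula shows that
\begin{equation}\label{values}
\mathcal E(\lambda)=
\begin{cases}
1&\text{if $\ip{\alpha^\vee,\lambda}=0$ for all $\alpha\in\Sigma$,}\\
0&\text{if $\ip{\alpha^\vee,\lambda}=-1$ for some $\alpha\in\Sigma$.}
\end{cases}
\end{equation}
The corresponding statements hold for $\mathcal E_H$ and
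$\Sigma_H=\{\beta:c_\beta\ne0\}$. We shall use the fact that an exponential polynomial on
$\Z$ which vanishes at all positive integers is identically zero.

\emph{Step 3: $M$ is bounded.}
Suppose that $M\to\infty$. We may assume that $r_p(\xi)e^{-M\ip{\rho,\xi^+}}$ converges to
some $r'(\xi)$ for every $\xi$, and that $|r'(\xi_0)|=1$ for some $\xi_0\ne0$. Take
$\lambda=n\xi_0^+$ in \eqref{compare} and divide by $z^\lambda e^{M\ip{\rho,\lambda}}$. In
the limit,
\[
0=\sum_{\substack{\xi\in\Lambda_H^+\cap W\xi_0\\ r'(\xi)\ne0}}
r'(\xi)^n\mathcal E_H(n\xi)\qquad(n\ge1).
\]
The right side is an exponential polynomial in $n$. Its value at $n=0$ is the number of
terms, which is positive. This is a contradiction.

So $M$ is bounded, and we may assume that $r_p(\xi)\to r(\xi)$ for every $\xi$. Now
\eqref{compare} gives
\begin{equation}\label{identity}
\mathcal E(\lambda)=\sum_{\xi\in\Lambda_H^+\cap W\lambda}r(\xi)\mathcal E_H(\xi)
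\qquad(\lambda\in\Lambda^+).
\end{equation}

\emph{Step 4: only one chamber contributes.}
Since $\mathcal E(0)=1$, every $\lambda\in\Lambda^+$ has a positive multiple at which
$\mathcal E$ is nonzero. Apply this to a generic $\lambda$. Then \eqref{identity} shows
that $\TT_H=\TT$, and that $r(\xi)\ne0$ for some $\GG$-regular $\xi\in\Lambda_H^+$. Choose
the positive roots of $\GG$ anew so that $\xi$ is dominant; this does not change $r_p$.
The positive coroots of $\HH$ are now positive coroots of $\GG$.

On $\Lambda^+$ the function $r$ is multiplicative, and it is nonzero at an interior point.
So it vanishes nowhere on $\Lambda^+$. It follows that
\begin{equation}\label{match}
y^\lambda=\chi_p(\lambda)\,p^{\ip{\rho-\rho_H,\lambda}}z^\lambda\qquad(\lambda\in\Lambda),
\end{equation}
where the characters $\chi_p$ converge to a character $\chi$ that agrees with $r$ on
$\Lambda^+$. If $\lambda\in\Lambda^+$ and $\xi\in\Lambda_H^+\cap W\lambda$ is different
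from $\lambda$, then
$r_p(\xi)=\chi_p(\xi)p^{\ip{\rho,\xi-\lambda}}z^{\xi-\lambda}\to0$. So \eqref{identity}
becomes
\begin{equation}\label{final}
\mathcal E(\lambda)=\chi(\lambda)\mathcal E_H(\lambda).
\end{equation}
Both sides are exponential polynomials, so \eqref{final} holds on all of $\Lambda$.

\emph{Step 5: unitarity.}
Since $\GG$ is adjoint, the fundamental coweights $\varpi_\alpha$ belong to $\Lambda$.
Suppose first that every simple coroot of $\HH$ is simple for $\GG$. As $\HH\ne\GG$, some
$\varpi_\alpha$ is central in $\HH$. By \eqref{match}, $|y^{\varpi_\alpha}|\to\infty$. This
is impossible, because $\sigma$ has a unitary central character.

So some simple coroot $\beta$ of $\HH$ has $\ip{\rho,\beta}\ge2$. For every such $\beta$,
\eqref{match} and Lemma \ref{fpp} give
\[
p\ge|y^\beta|\asymp p^{\ip{\rho,\beta}-1}|z^\beta| .
\]
Hence $c_\beta=0$, $\ip{\rho,\beta}=2$, and $z^\beta$ is bounded. In particular $\Sigma_H$
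consists of simple coroots of $\GG$. Also $\beta=\alpha+\alpha'$ with
$\alpha,\alpha'\in\Sigma$. Since $\beta$ is simple for $\HH$, one of the two summands, say
$\alpha$, is not a coroot of $\HH$. By \eqref{values},
\[
\mathcal E(-\varpi_\alpha)=0,\qquad\mathcal E_H(-\varpi_\alpha)=1 .
\]
This contradicts \eqref{final}.
\end{proof}

\begin{cor}\label{noreductive}
Let $Z$ be an invariant set and $V\colon Z\to\cS$ a measurable equivariant map. Then for
$\nu_0$-almost all $x\in Z$ the identity component of $\NN_{V(x)}$ is not reductive.
\end{cor}
\begin{proof}
Otherwise some fibre $Z_0=V^{-1}(V_0)$ has positive measure, and $\NN=\NN_{V_0}$ has
reductive identity component $\HH$. Replace $Z$ by $\GQ Z_0$. Then
\[
[Z]=\NN(\Q)\bs\bigl(Z_0\times\GG(\Af)\bigr),
\]
and this set maps equivariantly to $N_p\bs G_p$, where $N_p=\NN(\Q_p)$. For good $p$ the
imprimitivity theorem identifies $E([Z])\cV$ with a representation
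$\Ind_{N_p}^{G_p}\sigma$, and $\Phi_Z\ne0$ with an eigenvector $f$ in it.

Every element of $\GG(\Af)$ has its $p$-component in $K_p$ for all large $p$. By dominated
convergence, the proportion of the mass of $f$ that lies on $N_p\bs N_pK_p$ tends to one as
$p\to\infty$. Enlarge $F$ so that each component of $\NN$ has an $F$-point. Then
$N_pK_p=H_pK_p$ for all large $p$ that split completely in $F$. As $H_p$ has finite index
in $N_p$, we may regard $f$ as an element of $\Ind_{H_p}^{G_p}\sigma$. This contradicts
Proposition \ref{local}.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $\mu$ is not absolutely continuous. Let $\nu$ be the normalized singular part
of $\nu_0$, and apply Proposition \ref{dichotomy} to it. We may assume that the resulting
set $Z$ is Haar-null, so that $\nu$ and $\nu_0$ are proportional on $Z$.

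Suppose that (I) holds, for a set $\Omega$. Let $p$ be a good prime at which $\GG$ splits,
and $P<G_p$ a Borel subgroup. Since stabilizers in $\Omega$ are finite, there is an
equivariant map $\Omega\to\Prob(G_p/P)$. Average it against the Reiter sequence, and take
a weak-$*$ limit in the dual of $L^1(Z,\nu;C(G_p/P))$. The limit is an equivariant map
$Z\to\Prob(G_p/P)$, which contradicts Proposition \ref{flags}.

So (II) holds. By Corollary \ref{noreductive}, for almost all $x\in Z$ the group
$\NN_{V(x)}$ has a nontrivial unipotent radical. By the theorem of Borel and Tits
\cite{BT} it is contained in a proper parabolic $\Q$-subgroup $\PP_x$. Making one choice
for each $\GQ$-orbit in $\cS$, we may assume that $\PP_x$ depends only on $V(x)$ and is
equivariant. We show that each of the three hypotheses excludes this.

(a) If $X$ is compact then $\GG$ is anisotropic, and has no proper parabolic
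$\Q$-subgroup.

(b) Let $p$ be the given prime. Shrink $Z$ so that all $\PP_x$ lie in one conjugacy class.
Then $x\mapsto\PP_x(\Q_p)$ is an equivariant map to a space $G_p/P$, contrary to
Proposition \ref{flags}.

(c) Right translation by $A$ preserves the class of $\nu$, so $\PP_{xa}=\PP_x$ almost
everywhere for each $a\in A$. Let $w_x$ be a rational vector spanning the top exterior
power of the nilradical of $\Lie\PP_x$. Choose a real norm on the exterior algebra of
$\lieg$, and $p$-adic norms coming from a $\Kf$-stable lattice. By the product formula,
\[
h(g)=\prod_v\norm{\Ad(g_v)^{-1}w_{g_\infty}}_v
\]
is a well-defined function on the image of $[Z]$ in $X$. If $a\in A$ does not fix
$\Ad(g_\infty)^{-1}w_{g_\infty}$, then $h(ga^n)\to\infty$ as $n\to+\infty$ or as
$n\to-\infty$. By Poincar\'e recurrence this happens only on a $\mu$-null set. So for
almost all $x\in Z$, the group $A$ lies in $x^{-1}\PP_x(\R)x$ and acts with determinant one
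on its nilradical. But $\GG$ is $\Q$-simple, so this parabolic subgroup meets each simple
factor of $G$ in a proper parabolic subgroup. A maximal split torus of a proper parabolic
subgroup does not act with determinant one on the nilradical. This is the required
contradiction.
\end{proof}

Theorem \ref{main1} is a special case of part (a).

\begin{proof}[Proof of Corollary \ref{null}]
Otherwise there are Hecke eigenfunctions $\phi_j$ that give mass greater than $\eps$ to
the $1/j$-neighbourhood of $C$. Any weak-$*$ limit gives mass at least $\eps$ to $C$,
contrary to Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aque}]
Let $\bar\mu$ be a weak-$*$ limit on $Y$. We use the microlocal lift of \cite{SV1}, in
Silberman's form \cite{Sil} which allows degenerate sequences. Along a subsequence it
provides unit vectors $\tilde\phi_j$ in the $G^\circ$-representations generated by the
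$\phi_j$, such that $|\tilde\phi_j|^2dx$ converges to a lift $\mu$ of $\bar\mu$ which is
invariant under a nontrivial connected subgroup $A_1$ of an $\R$-split torus. The
$\tilde\phi_j$ are Hecke eigenfunctions. By part (a) or (c) of Theorem \ref{main2}, $\mu$
has a density, and this density is $A_1$-invariant. By Mautner's lemma and strong
approximation, $A_1$ acts ergodically on each connected component of $X$. So the density
is constant on each component.
\end{proof}

\end{document}
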